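# Kobayashi isometries between convex domains are products of holomorphic and antiholomorphic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D,\Omega$ be Kobayashi hyperbolic convex domains in complex Banach spaces, for instance bounded convex domains in $\mathbb C^n$. We prove that for every bijection $f:D\to\Omega$ preserving the Kobayashi distance there are linear product decompositions $D=D_+\times D_-$ and $\Omega=\Omega_+\times\Omega_-$ in which $f$ is the product of a biholomorphic and an anti-biholomorphic map. In particular, if $D$ is not a product, then $f$ is holomorphic or antiholomorphic. This settles the holomorphicity problem for Kobayashi isometries between convex domains, with no assumption of smoothness, strict convexity or finite dimension. The proof obtains a derivative for $f$ from Kurik's averaged defect estimate, and splits this derivative by following extreme functionals along complex geodesics. As a corollary, we obtain a Mazur–Ulam theorem for the Kobayashi distance on unit balls.

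## 1 Introduction

Biholomorphic and anti-biholomorphic maps preserve the Kobayashi distance. So does a product of one map of each kind, such as $(z,w)\mapsto(z,\bar w)$ on the bidisc. Whether there are any other isometries is a long-standing problem; see the discussions in [1], [2], [3]. A negative answer is known for $C^3$ strongly convex domains in $\mathbb C^n$ by Gaussier and Seshadri [2], and for bounded strictly convex domains by Antonakoudis [4]. Without strict convexity, geodesics need not be unique, and the known results concern special domains: products of balls [5], [6], and more recently the diamond $\{|z_1|+|z_2|<1\}$, for $C^1$ maps [3], [7]. See also [8] for bounded symmetric domains.

We show that there are no other isometries between hyperbolic convex domains, in any dimension. Unlike [2] and [4], we assume surjectivity. In this generality we have to, as the isometric embedding $\zeta\mapsto(\zeta,|\zeta|)$ of the disc into the bidisc shows. Non-convex domains are not treated.

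Our starting point is an idea of Kurik [9, §§4.1–4.2]. He bounds the failure of a map to be affine by a second difference of the norm, and makes that difference small by averaging over a segment. Since this requires neither smoothness nor compactness, it shows that $f$ is $C^1$ in every Banach space. (In finite dimensions one could use [10] instead.) A discrete form of the same averaging shows in §4.7 that the splitting of the derivative does not depend on the point.

As in [2] and [4], we compare an isometrically embedded disc with the complex geodesics through pairs of its points. We work with their dual maps, in the sense of Lempert [11], because these remain rigid when the geodesics do not. This reduces the problem to a lemma in one variable.

## 2 Statements of results

We write $\varrho$ for the Poincaré distance on the unit disc $\mathbb D$, normalized by $\varrho(0,t)=\operatorname{artanh}|t|$. On a convex domain, $k$ denotes the Kobayashi distance and $\|v\|_x$ the Kobayashi–Royden length of the vector $v$ at $x$. The domain is *hyperbolic* if $\|\cdot\|_x$ is an equivalent norm for some $x$. Bounded convex domains are hyperbolic, and in $\mathbb C^n$ so are all convex domains containing no complex line [12].

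**Theorem 1.** *Let $D\subseteq X$ and $\Omega\subseteq Y$ be hyperbolic convex domains in complex Banach spaces, and let $f:D\to\Omega$ be a bijection preserving the Kobayashi distance. Then there are decompositions $X=X_+\oplus X_-$ and $Y=Y_+\oplus Y_-$ into closed complex subspaces, possibly zero, and convex domains $D_\pm\subseteq X_\pm$, $\Omega_\pm\subseteq Y_\pm$, such that*

$$D=D_+\times D_-,\qquad \Omega=\Omega_+\times\Omega_-,\qquad f=f_+\times f_-,$$

*where $f_+:D_+\to\Omega_+$ is biholomorphic and $f_-:D_-\to\Omega_-$ is anti-biholomorphic.*

Let $\mathcal G$ be the convex cone of holomorphic functions on $\mathbb D$ of the form

$$N(\zeta)=c-\bar c\zeta^2+\zeta q(\zeta),\qquad c\in\mathbb C,\quad \operatorname{Re}q\ge0. \tag{1}$$

Up to sign, these are the generators of semigroups of holomorphic self-maps of $\mathbb D$, studied by Berkson and Porta [13].

**Lemma 2.** *Let $U,V:\mathbb D\to\mathbb C$ be bounded continuous functions that vanish at $0$ and are real-differentiable there. Suppose that for every automorphism $m$ of $\mathbb D$, the function*

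$$t\mapsto \frac{U(m(t))}{m'(t)}+\frac{V(m(t))}{\overline{m'(t)}}\qquad(-1<t<1)$$

*is the restriction of a member of $\mathcal G$. Then $\operatorname{Re}\partial U(0)\ge0$ and $\operatorname{Re}\bar\partial V(0)\ge0$.*

## 3 Proof of Lemma 2

### 3.1 Properties of the cone

We record four facts about $\mathcal G$. The last two are needed only in Section 4.

**(G1)** *If $N_j\in\mathcal G$ converge pointwise on $(-1,1)$, they converge locally uniformly to a member of $\mathcal G$.* Indeed, the numbers $c_j$ and $q_j(\frac12)$ converge. So the $q_j$ are locally bounded, and Vitali's theorem applies.

**(G2)** *For $N\in\mathcal G$ and $\zeta\ne0$ we have*

$$\operatorname{Re}\frac{N(\zeta)}{\zeta}\ge-|N(0)|\,\frac{1-|\zeta|^2}{|\zeta|}.$$

*If $N(0)=0$, then $\operatorname{Re}N'(0)\ge0$, and $N'(0)=0$ forces $N=0$.* This follows from (1) and the minimum principle for $\operatorname{Re}q$.

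**(G3)** *If $g:\mathbb D\to\mathbb D$ is holomorphic, then $\mathrm{id}-g\in\mathcal G$.*

**(G4)** *Let $N_0,N_1\in\mathcal G$, and let $r$ be a rational function with $0\le r\le1$ on the unit circle $\mathbb T$. If $(1-r)N_0+rN_1$ is holomorphic on $\mathbb D$, then it belongs to $\mathcal G$.*

To prove these two, let $N$ be holomorphic on $\mathbb D$, and let $R$ be rational, finite and real on $\mathbb T$. Let $\langle N,R\rangle$ be the real part of the sum of the residues of $RN/\zeta^2$ in $\mathbb D$. Write $N$ as in (1), with no sign condition on $q$. Residues depend continuously on $N$, so for normalized arc length $\nu$,

$$\langle N,R\rangle=\lim_{s\uparrow1}\int_{\mathbb T}R(\zeta)\operatorname{Re}\frac{N(s\zeta)}{\zeta}\,d\nu=\lim_{s\uparrow1}\int_{\mathbb T}R(\zeta)\operatorname{Re}q(s\zeta)\,d\nu .$$

Poisson kernels are restrictions of rational functions. Hence $N\in\mathcal G$ if and only if $\langle N,R\rangle\ge0$ whenever $R\ge0$ on $\mathbb T$. The first integral now gives (G3), and (G4) follows from

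$$\langle(1-r)N_0+rN_1,R\rangle=\langle N_0,(1-r)R\rangle+\langle N_1,rR\rangle .$$

### 3.2 Averaging over rotations

Replace $U$ and $V$ by the averages over $\theta$ of $e^{-i\theta}U(e^{i\theta}\zeta)$ and $e^{i\theta}V(e^{i\theta}\zeta)$. This does not change $\partial U(0)$ or $\bar\partial V(0)$. The hypothesis survives: apply it to the automorphisms $e^{i\theta}m$, and use (G1) on Riemann sums. Thus we may assume

$$U(\zeta)=\zeta\,a(|\zeta|^2),\qquad V(\zeta)=\bar\zeta\,b(|\zeta|^2),$$

where $a,b$ are bounded and continuous on $[0,1)$, with $a(0)=\partial U(0)$ and $b(0)=\bar\partial V(0)$.

For $0\le\varepsilon<1$ take $m(t)=(t+i\varepsilon)/(1-i\varepsilon t)$. For real $t$,

$$|m(t)|^2=s(t):=\frac{t^2+\varepsilon^2}{1+\varepsilon^2t^2},\qquad \frac{m(t)}{m'(t)}=\frac{(1+\varepsilon^2)t+i\varepsilon(1-t^2)}{1-\varepsilon^2}.$$

So there is $N_\varepsilon\in\mathcal G$ with

$$N_\varepsilon(t)=(1+\varepsilon^2)\,t\,(a+b)(s(t))+i\varepsilon(1-t^2)\,(a-b)(s(t))\qquad(-1<t<1). \tag{2}$$

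The case $\varepsilon=0$ shows that $a+b$ extends holomorphically to $\mathbb D$. For $\varepsilon>0$, note that $s(t)$ is an automorphism of $\mathbb D$ applied to $t^2$. The even part of (2) therefore shows that the restriction of $a-b$ to $[\varepsilon^2,1)$ extends holomorphically to $\mathbb D$. These extensions coincide, and by continuity they agree with $a-b$ on all of $[0,1)$.

Hence (2) holds for all $t\in\mathbb D$. Since $s(\pm i\varepsilon)=0$, we get

$$\frac{N_\varepsilon(i\varepsilon)}{i\varepsilon}=2(1+\varepsilon^2)a(0),\qquad \frac{N_\varepsilon(-i\varepsilon)}{-i\varepsilon}=2(1+\varepsilon^2)b(0),\qquad N_\varepsilon(0)=i\varepsilon(a-b)(\varepsilon^2).$$

By (G2),

$$2(1+\varepsilon^2)\min\{\operatorname{Re}a(0),\operatorname{Re}b(0)\}\ge-(1-\varepsilon^2)\,|(a-b)(\varepsilon^2)| .$$

As $a-b$ is bounded on $[0,1)$, letting $\varepsilon\uparrow1$ finishes the proof. □

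## 4 Proof of Theorem 1

A *disc in $D$* is a holomorphic map $\mathbb D\to D$. The letters $\sigma,\tau$ denote discs in $D$, and $\varphi$ denotes a holomorphic map $D\to\mathbb D$. We often write the action of a functional as a product. The general facts proved below for $D$ apply equally to $\Omega$.

### 4.1 Invariant norms, comparison estimates

We rely on the following result.

**Theorem** (Lempert [11], [14]; Dineen–Timoney–Vigué [15]; see also [16])**.** *On a convex domain $D$ in a complex Banach space,*

$$k(x,y)=\inf\{\varrho(0,t):\sigma(0)=x,\ \sigma(t)=y\}=\sup_\varphi\varrho(\varphi(x),\varphi(y)),$$

$$\|v\|_x=\inf\{\lambda>0:\sigma(0)=x,\ \lambda\sigma'(0)=v\}=\sup\{|d\varphi(x)v|:\varphi(x)=0\}.$$

Let $\|\cdot\|_x^*$ be the norm on $X^*$ dual to $\|\cdot\|_x$, and let $K_x$ be its closed unit ball. By the theorems of Tychonoff and Montel, the maps $\varphi$ vanishing at $x$ form a pointwise compact convex set, on which each $\varphi\mapsto d\varphi(y)v$ is continuous. So the suprema above are attained, and the Hahn–Banach theorem gives

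$$K_x=\{d\varphi(x):\varphi(x)=0\},\qquad \|\xi\|_x^*=\sup\{\operatorname{Re}\xi(\sigma'(0)):\sigma(0)=x\}. \tag{3}$$

Convex combinations of discs are discs, so $x\mapsto\|\xi\|_x^*$ is concave.

A point lies in $D$ exactly when $\operatorname{Re}\ell>0$ there for every continuous complex affine function $\ell$ with $\operatorname{Re}\ell>0$ on $D$. For such $\ell$, and with $E=e^{2k(x,y)}$, the Schwarz–Pick lemma gives

$$|d\ell(v)|\le2\operatorname{Re}\ell(x)\|v\|_x,\qquad|\ell(y)-\ell(x)|\le(E-1)\operatorname{Re}\ell(x),\qquad\operatorname{Re}\ell(y)\ge E^{-1}\operatorname{Re}\ell(x). \tag{4}$$

These inequalities show, respectively, that:

- $x+v\in D$ whenever $\|v\|_x<\frac12$;
- $x+\zeta(y-x)\in D$ whenever $|\zeta|(E-1)<1$;
- $z\mapsto y+E^{-1}(z-x)$ maps $D$ into itself.

From the last two we obtain

$$\|y-x\|_x\le e^{2k(x,y)}-1,\qquad\|v\|_y\le e^{2k(x,y)}\|v\|_x. \tag{5}$$

In particular, the $k$-bounded sets are the bounded sets at positive distance from $X\setminus D$. On such a set, the norms $\|\cdot\|_x$ are uniformly equivalent to the norm of $X$, and $k$ is bi-Lipschitz equivalent to the norm distance.

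Finally, let $\varphi(x)=0$ and $\|u\|_x\le\rho\le\frac18$. The Cauchy estimates give $\varphi(x+u)=d\varphi(x)u+O(\rho^2)$. Taking the supremum over $\varphi$, we get

$$k(x+u,x+w)=\|u-w\|_x+O(\rho^2)\qquad(\|u\|_x,\|w\|_x\le\rho), \tag{6}$$

with an absolute implied constant.

### 4.2 Obtaining a derivative by averaging

Fix $x\in D$, use the norms $\|\cdot\|_x$ and $\|\cdot\|_{f(x)}$ without subscripts, and put $Fu=f(x+u)-f(x)$. Apply (5) and (6) to $f$ and to $f^{-1}$. For $\rho$ below an absolute constant, we find $\delta=O(\rho^2)$, with $\delta\le\rho/8$, such that

$$\big|\,\|Fu-Fw\|-\|u-w\|\,\big|\le\delta\qquad(\|u\|,\|w\|\le2\rho),$$

and such that every vector of norm $\rho$ equals $Fa$ for some $a$ with $\|a\|\le\rho+\delta$.

We now run Kurik's argument with this error term. Let $\|v\|=1$ and $0<t\le\rho$, and suppose that the defect $\Delta=F(tv)+F(-tv)$ is nonzero. Choose $a$ as above with $Fa=-\rho\Delta/\|\Delta\|$. Put $h=\rho/8$ and $g(s)=\|a+sv\|$.

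For $|s|\le h$, let $\lambda$ be a real functional of norm one that norms $F(a+sv)$. Then

$$\lambda(Fa)\ge\rho-2(h+\delta)\ge\frac\rho2,\qquad\lambda(F(\pm tv))\ge g(s)-g(s\mp t)-2\delta .$$

It follows that

$$\frac{\|\Delta\|}2\le-\lambda(\Delta)\le g(s+t)+g(s-t)-2g(s)+4\delta .$$

The integral of the second difference over $[-h,h]$ equals

$$\int_0^t\big(g(h+s)-g(h+s-t)\big)\,ds-\int_0^t\big(g(-h+s)-g(-h+s-t)\big)\,ds,$$

which is at most $2t^2$ because $g$ is 1-Lipschitz. Hence $\|\Delta\|\le16t^2/\rho+8\delta$.

We choose $\rho=t^{2/3}$ and return to the original norms. For small $u$, and locally uniformly in $x$, this gives

$$\|f(x+u)+f(x-u)-2f(x)\|\le C\|u\|^{4/3}. \tag{7}$$

By (7), consecutive terms of the sequence $2^n(f(x+2^{-n}v)-f(x))$ differ by $O(2^{-n/3}\|v\|^{4/3})$. So it has a limit $T_xv$, and for small $v$,

$$\|f(x+v)-f(x)-T_xv\|\le C'\|v\|^{4/3}. \tag{8}$$

Applying (7) to the points $x+2^{-n}v$, $x+2^{-n}w$ and their midpoint gives $T_xv+T_xw=T_x(v+w)$. By (6), $\|T_xv\|_{f(x)}=\|v\|_x$. Thus $T_x$ is real-linear, and it is the Fréchet derivative $df(x)$.

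Comparing (8) at $x$ and at $y$ on vectors of length $\|x-y\|$ gives $\|T_x-T_y\|=O(\|x-y\|^{1/3})$. All of this also applies to $f^{-1}$. So $f$ is a $C^1$ diffeomorphism, and $df(x)$ is a real-linear isometry of $(X,\|\cdot\|_x)$ onto $(Y,\|\cdot\|_{f(x)})$.

Define $J_xv=df(x)^{-1}(i\,df(x)v)$. Then $J_x^2=-I$, and $J_x$ is norm-continuous in $x$. Sections 4.3–4.6 prove the following.

**Claim.** *For every $x\in D$ and $v\in X$, some $\xi\in K_x$ satisfies $\xi(v)=\|v\|_x$ and $\xi J_x=\pm i\xi$.*

### 4.3 Arranging that extremal discs exist

We may prove the Claim under the assumption that the infima in Lempert's theorem are attained in $D$ and in $\Omega$. In finite dimensions this holds by (5) and Montel's theorem.

In general, let $\hat X$ be an ultrapower of $X$ over $\mathbb N$, and let $\hat D\subseteq\hat X$ consist of the classes of $k$-bounded sequences in $D$. By §4.1, $\hat D$ is a convex domain containing $D$.

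Consider discs $\sigma_n$ and maps $\varphi_n$ with $\sigma_n(0)=x_n$ and $\varphi_n(x_n)=0$, where $(x_n)$ is $k$-bounded. By (5) and the Cauchy estimates, their ultralimits are holomorphic maps $\mathbb D\to\hat D$ and $\hat D\to\mathbb D$, whose derivatives are the ultralimits of the derivatives. Choosing $\sigma_n$ and $\varphi_n$ asymptotically extremal, we see that

$$k([x_n],[y_n])=\lim k(x_n,y_n),\qquad\|[v_n]\|_{[x_n]}=\lim\|v_n\|_{x_n},$$

and that both infima are attained in $\hat D$.

Thus $\hat D$ and $\hat\Omega$ are hyperbolic, and $f$ extends to a bijective isometry $\hat f:\hat D\to\hat\Omega$. At $x\in D$, the derivative $d\hat f(x)$ extends $df(x)$. The Claim for $\hat f$ therefore implies the Claim for $f$, by restricting $\xi$ to $X$. We keep the attainment assumption until the end of §4.6.

### 4.4 Rigidity of dual maps

Call a holomorphic map $\Lambda:\mathbb D\to X^*$ a *dual* of the disc $\tau$ if

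$$\Lambda(0)\tau'(0)=1,\qquad\Lambda\cdot(\tau-\sigma)\in\mathcal G\quad\text{for every disc }\sigma\text{ in }D.$$

Duals have the following properties.

**(D1)** *If $\varphi\circ\tau=\mathrm{id}$, then $d\varphi\circ\tau$ is a dual of $\tau$.*

Apply (G3) to $\varphi((1-s)\tau+s\sigma)$, divide by $s$, and let $s\downarrow0$ using (G1).

**(D2)** *If $\Lambda$ is a dual of $\tau$, then $\Lambda\tau'\equiv1$ and $\Lambda(0)\in K_{\tau(0)}$. If moreover $\sigma(0)=\tau(0)$ and $\Lambda(0)\sigma'(0)=1$, then $\Lambda\sigma\equiv\Lambda\tau$, so $\Lambda$ is also a dual of $\sigma$.*

Testing with the discs $\tau(e^{is}\zeta)$ and letting $s\to0$ from either side gives $\pm i\zeta\Lambda\tau'\in\mathcal G$. So $\Lambda\tau'$ is real, hence constant. If $\sigma(0)=\tau(0)$, then $\Lambda\cdot(\tau-\sigma)$ vanishes at $0$ and has derivative $1-\Lambda(0)\sigma'(0)$ there. The remaining assertions follow from (G2) and (3).

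**(D3)** *Let $\Lambda,\Lambda_1$ be duals of $\tau$, with $\Lambda(0)$ extreme in $K_{\tau(0)}$. If they agree at some $\zeta_0\in\mathbb D$, they agree everywhere.*

We use real rational multipliers, a device going back to de Leeuw and Rudin [17]. Suppose that $W=\Lambda_1-\Lambda$ vanishes to the exact finite order $n\ge0$ at $0$. If $n\ge1$, put

$$r_\pm=\tfrac12\pm\tfrac14(\zeta^n+\zeta^{-n}).$$

If $n=0$, then $\zeta_0\ne0$, and for small $\varepsilon>0$ we put

$$r_+=\varepsilon,\qquad r_-=\varepsilon\,\frac{(\zeta+\zeta_0)(1+\bar\zeta_0\zeta)}{(\zeta-\zeta_0)(1-\bar\zeta_0\zeta)} .$$

In both cases $0\le r_\pm\le1$ on $\mathbb T$, the maps $r_\pm W$ are holomorphic on $\mathbb D$, and their values at $0$ are nonzero and opposite. Since $W\tau'\equiv0$, (G4) shows that $\Lambda+r_\pm W$ are duals of $\tau$. By (D2), their values at $0$ lie in $K_{\tau(0)}$. This contradicts the extremality of $\Lambda(0)$.

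**(D4)** *If $\Lambda$ is as in (D1) and $\Lambda(0)$ is extreme in $K_{\tau(0)}$, then $\Lambda(\zeta_0)/(1-|\zeta_0|^2)$ is extreme in $K_{\tau(\zeta_0)}$ for every $\zeta_0\in\mathbb D$.*

This functional lies in $K_{\tau(\zeta_0)}$ by the Schwarz–Pick lemma. Suppose it is the midpoint of $\xi_1,\xi_2\in K_{\tau(\zeta_0)}$. As $\|\tau'(\zeta_0)\|_{\tau(\zeta_0)}\le(1-|\zeta_0|^2)^{-1}$, both $\xi_j$ take the value $(1-|\zeta_0|^2)^{-1}$ at $\tau'(\zeta_0)$.

By (3), there are maps $\varphi_j$ sending $\tau(\zeta_0)$ to $\zeta_0$, with derivative $(1-|\zeta_0|^2)\xi_j$ there. The Schwarz lemma gives $\varphi_j\circ\tau=\mathrm{id}$, so $\Lambda_j=d\varphi_j\circ\tau$ are duals of $\tau$. Their mean agrees with $\Lambda$ at $\zeta_0$, hence everywhere by (D3). Extremality now gives $\Lambda_j(0)=\Lambda(0)$. So $\Lambda_j=\Lambda$ by (D3), and $\xi_1=\xi_2$.

### 4.5 Transporting extremal functions through $f$

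Let $y,z\in D$ and $0<t<1$, with $k(y,z)=\varrho(0,t)$. Let $\mathcal E$ be the compact convex set of maps $\varphi$ with $\varphi(y)=0$ and $\varphi(z)=t$. We need the following instance of Danskin's formula for the derivative of a maximum:

$$\lim_{s\downarrow0}\frac{k(y+su,z+sw)-k(y,z)}{s}=\max_{\varphi\in\mathcal E}\operatorname{Re}\left(\frac{d\varphi(z)w}{1-t^2}-d\varphi(y)u\right). \tag{9}$$

To verify it, note that if $\varphi(y)=0$ and $\varphi(z)=r\in[t/2,t]$, then

$$\varrho\big(\varphi(y+su),\varphi(z+sw)\big)=\varrho(0,r)+s\operatorname{Re}\left(\frac{d\varphi(z)w}{1-r^2}-d\varphi(y)u\right)+O(s^2),$$

uniformly in $\varphi$. Taking $\varphi\in\mathcal E$ gives the lower bound in (9). For the upper bound, take $\varphi_s$ extremal for the perturbed pair, normalized by $\varphi_s(y)=0$ and $\varphi_s(z)=r_s\in[0,t]$. Then $r_s\to t$, so all cluster points of $\varphi_s$ lie in $\mathcal E$. Since $\varrho(0,r_s)\le k(y,z)$, the expansion gives the upper bound.

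The pairs $(\operatorname{Re}d\varphi(y),\operatorname{Re}d\varphi(z))$ with $\varphi\in\mathcal E$ form a weak\*-compact convex set, which is therefore determined by the left side of (9). Since $f$ is a differentiable isometry and $k$ is locally Lipschitz, $f$ preserves these directional derivatives. We conclude:

**(T)** *Let $\chi:\Omega\to\mathbb D$ be holomorphic, with $\chi(f(y))=0$ and $\chi(f(z))=t$, where $t\neq0$ is real and $\varrho(0,t)=k(y,z)$. Then there is a holomorphic $\varphi:D\to\mathbb D$ with $\varphi(y)=0$ and $\varphi(z)=t$, such that $\operatorname{Re}d\varphi=\operatorname{Re}d(\chi\circ f)$ at both $y$ and $z$.*

Negative $t$ reduces to positive $t$ by changing the signs of $\chi$ and $\varphi$.

### 4.6 Proving the Claim

Let $\|v\|_x=1$. By the Krein–Milman theorem, some extreme point $\eta$ of $K_{f(x)}$ satisfies $\eta(df(x)v)=1$. Choose a disc $\omega$ in $\Omega$ and a holomorphic map $\chi:\Omega\to\mathbb D$ with

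$$\omega(0)=f(x),\qquad\omega'(0)=df(x)v,\qquad\chi(f(x))=0,\qquad d\chi(f(x))=\eta .$$

By the Schwarz lemma, $\chi\circ\omega=\mathrm{id}$. Hence $\psi=f^{-1}\circ\omega$ is a $C^1$ isometric embedding of $\mathbb D$ into $D$. Write

$$d(\chi\circ f)(\psi(\zeta))=A(\zeta)+\overline{B(\zeta)},$$

where $A(\zeta),B(\zeta)\in X^*$ are complex-linear and the bar conjugates values. The maps $A,B$ are continuous. By the Schwarz–Pick lemma,

$$\|A(\zeta)\|^*_{\psi(\zeta)},\ \|B(\zeta)\|^*_{\psi(\zeta)}\le1-|\zeta|^2. \tag{10}$$

Fix an automorphism $m$ of $\mathbb D$. For $-1<t<1$ put

$$\gamma(t)=\psi(m(t)),\qquad\Xi(t)=\frac{A(m(t))}{m'(t)}+\frac{B(m(t))}{\overline{m'(t)}} .$$

Thus $\Xi(t)$ is the complex-linear functional having the same real part as $d(m^{-1}\circ\chi\circ f)(\gamma(t))$. Surjective real-linear isometries preserve extreme points, so (D1) and (D4), applied in $\Omega$, show that $\Xi(0)$ is extreme in $K_{\gamma(0)}$.

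For each $t\ne0$, apply (T) to $m^{-1}\circ\chi$. It gives $\varphi_t$ with

$$\varphi_t(\gamma(0))=0,\quad\varphi_t(\gamma(t))=t,\quad d\varphi_t(\gamma(0))=\Xi(0),\quad d\varphi_t(\gamma(t))=\Xi(t).$$

Choose a disc $\tau_t$ with $\tau_t(0)=\gamma(0)$ and $\tau_t(t)=\gamma(t)$. Then $\varphi_t\circ\tau_t$ fixes two points and is the identity. So $\Lambda_t=d\varphi_t\circ\tau_t$ is a dual of $\tau_t$, with $\Lambda_t(0)=\Xi(0)$ and $\Lambda_t(t)=\Xi(t)$.

Put $\tau=\tau_{1/2}$ and $\Lambda=\Lambda_{1/2}$. Since $\Xi(0)\tau'(0)=1$, (D2) shows that each $\Lambda_t$ is a dual of $\tau$, and that $\Lambda_t\tau\equiv\Lambda_t\tau_t$. By (D3), $\Lambda_t=\Lambda$. Hence for every disc $\sigma$ in $D$,

$$\Xi(t)\big(\gamma(t)-\sigma(t)\big)=\Lambda(t)\big(\tau(t)-\sigma(t)\big)\qquad(-1<t<1). \tag{11}$$

The right side is the restriction of a member of $\mathcal G$.

Now let $\sigma_0$ be a disc with $\sigma_0(0)=x$ that extends holomorphically, with values in $D$, to a neighbourhood of $\overline{\mathbb D}$. Put

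$$U=A\cdot(\psi-\sigma_0),\qquad V=B\cdot(\psi-\sigma_0).$$

These functions are continuous, vanish at $0$, and are differentiable there. By (5), $\|\psi(\zeta)-\sigma_0(\zeta)\|_{\psi(\zeta)}=O\big((1-|\zeta|)^{-1}\big)$, so they are bounded by (10). Taking $\sigma=\sigma_0\circ m$ in (11) verifies the remaining hypothesis of Lemma 2. We obtain

$$\operatorname{Re}A(0)\big(\partial\psi(0)-\sigma_0'(0)\big)\ge0 .$$

Repeat this with $\sigma_0(\bar\zeta)$ in place of $\sigma_0(\zeta)$ in the definitions of $U$ and $V$. This time use the holomorphic disc $\sigma(\zeta)=\sigma_0\big(\overline{m(\bar\zeta)}\big)$ in (11). Lemma 2 gives

$$\operatorname{Re}B(0)\big(\bar\partial\psi(0)-\sigma_0'(0)\big)\ge0 .$$

Discs such as $\sigma_0$ suffice to compute the supremum in (3). Therefore

$$\|A(0)\|_x^*+\|B(0)\|_x^*\le\operatorname{Re}\big(A(0)\partial\psi(0)+B(0)\bar\partial\psi(0)\big)=1,$$

where the equality comes from differentiating $\chi\circ f\circ\psi=\mathrm{id}$.

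The functional $\xi=A(0)+B(0)$ is extreme in $K_x$ and satisfies $\xi(v)=1$. The last inequality thus forces $A(0)=\lambda\xi$ and $B(0)=(1-\lambda)\xi$ for some $\lambda\in[0,1]$. On the other hand,

$$\operatorname{Re}\big(i\eta\circ df(x)\big)=\operatorname{Re}\big(i(A(0)-B(0))\big)=(2\lambda-1)\operatorname{Re}(i\xi),$$

and the left side has norm one. So $\lambda\in\{0,1\}$. Thus $\eta\circ df(x)$ is either $\xi$ or $\bar\xi$, and accordingly $\xi J_x=i\xi$ or $\xi J_x=-i\xi$. The Claim is proved.

### 4.7 Showing that the splitting is constant

The functionals in the Claim separate points and annihilate the range of $J_xi-iJ_x$. So $J_x$ is complex-linear, and $P(x)=\frac12(I-iJ_x)$ is a complex-linear projection. We have $J_x=i$ on its range and $J_x=-i$ on its kernel.

Each functional $\xi$ from the Claim satisfies $\xi P(x)=\xi$ or $\xi P(x)=0$. Hence, for all $v\in X$ and $\xi\in X^*$,

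$$\|v\|_x=\max\{\|P(x)v\|_x,\|v-P(x)v\|_x\},\qquad\|\xi\|_x^*=\|\xi P(x)\|_x^*+\|\xi-\xi P(x)\|_x^*. \tag{12}$$

We show that $P(x)$ does not depend on $x$. As in §4.2, the point is that second differences along a segment add up to boundary terms.

Fix $x,y\in D$ and $\xi_0$ with $\xi_0P(x)=\xi_0$. Divide $[x,y]$ by equally spaced points $z_0=x,\dots,z_n=y$, and write $P_j=P(z_j)$ and $|\cdot|_j=\|\cdot\|_{z_j}^*$. By (5), consecutive norms agree up to a factor $1+O(1/n)$. Define

$$\xi_j=\xi_{j-1}P_j,\qquad\eta_j=\xi_{j-1}-\xi_j,\qquad g_j=|\xi_j|_j,\qquad e_j=|\eta_j|_j .$$

By (12),

$$|\xi_{j-1}|_j=g_j+e_j. \tag{13}$$

We have $\eta_jP_j=0$, and $P$ is uniformly continuous on $[x,y]$. So for large $n$ and all $j$, $|\eta_jP_{j-1}|_{j-1}\le\frac12|\eta_j|_{j-1}$. Using (12) twice,

$$|\xi_j|_{j-1}=|\xi_{j-1}-\eta_jP_{j-1}|_{j-1}+|\eta_j-\eta_jP_{j-1}|_{j-1}\ge g_{j-1}. \tag{14}$$

By (13) and (14), consecutive $g_j$ agree up to a factor $1+O(1/n)$. Hence the $g_j$ are bounded independently of $n$, and both $g_j-g_{j-1}$ and $e_1$ are $O(1/n)$.

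Concavity of $z\mapsto\|\xi_j\|_z^*$, together with (13) and (14), gives

$$e_{j+1}\le2g_j-g_{j-1}-g_{j+1}\qquad(1\le j\le n-1).$$

Summing, we obtain

$$\sum_{j=1}^ne_j\le e_1+(g_1-g_0)+(g_{n-1}-g_n)=O(1/n).$$

So $\xi_n\to\xi_0$ in norm. Since $\xi_nP(y)=\xi_n$, we get $\xi_0P(y)=\xi_0$. This shows that $P(x)P(y)=P(x)$. The same argument for $I-P$ gives $P(x)P(y)=P(y)$. Thus $P(x)$ is a constant projection $P$, and we put $X_+=PX$ and $X_-=\ker P$.

### 4.8 Showing that the domains are products

After a translation, $0\in D$. Let $Z$ be a finite-dimensional complex subspace with $PZ\subseteq Z$. Let $b$ be a boundary point of $D\cap Z$ at which this set has a unique supporting hyperplane in $Z$. Choose $\ell\in X^*$ with $\operatorname{Re}\ell(b)=1$ and $\operatorname{Re}\ell<1$ on $D$, and put $x_t=(1-t)b$.

Let $w\in Z\cap\ker\ell$ and $M>0$. As $t\downarrow0$, the open sets $((D\cap Z)-b)/t$ increase to the half-space $\{\operatorname{Re}\ell<0\}$ of $Z$. They eventually contain the compact set $\{-b+\zeta w:|\zeta|\le M\}$. So $\|w\|_{x_t}\le1/(Mt)$ for small $t$. By (4), applied to $1-\ell$, and by (12),

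$$|\ell(Pw)|\le2t\|Pw\|_{x_t}\le2t\|w\|_{x_t}\le2/M .$$

Thus $\ell(Pw)=0$. It follows that $\ell P$ is a multiple of $\ell$ on $Z$, and the factor is $0$ or $1$ because $P^2=P$.

The closure of $D\cap Z$ is the intersection of its supporting half-spaces at such points $b$ [18, Theorem 18.8]. Each of them restricts only the $X_+$ component or only the $X_-$ component. So this closure is a product, and hence so is its interior $D\cap Z$. Any two points of $D$ lie in some such $Z$. We conclude that $D=D_+\times D_-$, where $D_+=PD$ and $D_-=(I-P)D$.

Applying all this to $f^{-1}$ gives $Y=Y_+\oplus Y_-$ and $\Omega=\Omega_+\times\Omega_-$. By definition,

$$X_\pm=\{v:df(x)(iv)=\pm i\,df(x)v\}\qquad(x\in D),$$

and $Y_\pm$ is described in the same way by $df(x)^{-1}$. Hence $df(x)X_\pm=Y_\pm$ for every $x$. As the factors are connected, $f=f_+\times f_-$. Here $f_+$ and $f_-$ are $C^1$ diffeomorphisms whose derivatives are complex-linear and conjugate-linear, respectively. □

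## Use of AI and formalization

The results and the text of this article were produced by an AI language model. The proofs have not been formalized in a proof assistant.

## Appendix A. Isometries of unit balls

For unit balls, Theorem 1 takes the form of the Mazur–Ulam theorem.

**Corollary 3.** *Let $f$ be a bijective Kobayashi isometry between the open unit balls of complex Banach spaces $X$ and $Y$. Then $X$ and $Y$ are real-linearly isometric. If $f(0)=0$, then $f$ is the restriction of a surjective real-linear isometry $X\to Y$.*

*Proof.* In Theorem 1, the factors $D_\pm$ and $\Omega_\pm$ are the open unit balls of $X_\pm$ and $Y_\pm$. So $X=X_+\oplus_\infty X_-$ and $Y=Y_+\oplus_\infty Y_-$. If $Y_-$ is given the conjugate complex structure, both $f_+$ and $f_-$ are biholomorphic.

Complex Banach spaces with biholomorphic open unit balls are linearly isometric [19], which gives the first assertion. By Cartan's theorem, a biholomorphic map between unit balls that fixes $0$ is linear [16], which gives the second. □
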